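# Segal's axioms for $\Phi^4_3$ on Riemannian bordisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the $\Phi^4_3$ model, non-perturbatively and for all values of the coupling and mass, as a functorial quantum field theory on three-dimensional Riemannian bordisms with product collars. State spaces are $L^2$ spaces of boundary fields, amplitudes are strictly positive kernels, and gluing holds exactly. On every closed three-manifold we prove convergence of the renormalized Gibbs measures, the Markov property across every smooth separating surface, and reflection positivity. On every closed surface we obtain a Hamiltonian with discrete spectrum and a unique vacuum.

## 1. Introduction

In Segal's formulation [Se], a quantum field theory assigns Hilbert spaces to closed hypersurfaces and operators to Riemannian bordisms. Gluing corresponds to composition, and disjoint union to tensor product. Kandel [Ka] constructed the free massive scalar theory in this sense in even dimensions, and projectively in all dimensions. Interacting examples are known in dimension two, notably $P(\phi)_2$ (Pickrell [Pi], Lin [Li]) and Liouville theory [GKRV].

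The basic interacting model in dimension three is $\Phi^4_3$, whose flat-space construction goes back to Glimm and Jaffe [GJ]. The best previous results towards Segal's axioms for it are the following.

* Barashkov and Gunaratnam [BGun] proved gluing and the Markov property for flat cylinders $[a,b]\times\mathbb T^2$ and flat tori, cut along slices $\{t\}\times\mathbb T^2$. They also proved that the Hamiltonian on $\mathbb T^2$ has discrete spectrum and a simple ground state. A central difficulty is that the boundary law is singular with respect to the Gaussian one.
* Bailleul, Dang, Ferdinand and Tô [BDFT], [Ba] constructed a $\Phi^4_3$ probability measure on closed three-manifolds as the invariant measure of a stochastic PDE. In [BDFT, §1.1] they list approximation by Gibbs measures, exponential moments, reflection positivity, the Markov property and Segal's axioms as open problems.

We prove Segal's axioms for arbitrary topology and curvature. To our knowledge this is the first interacting, non-topological theory constructed on the whole Riemannian bordism category of [Ka] in a dimension above two.

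**Conventions.** Manifolds are smooth, compact, oriented, Riemannian and possibly disconnected. Gluings respect orientations, but our constructions do not depend on them, and isometries may reverse them. A *bordism* $\Sigma$ is a three-manifold whose metric is a product near the boundary, and $\widehat\Sigma$ is its double. We write $\Delta\ge0$ for the Laplacian and $G=(\Delta+1)^{-1}$. The *law* of a variable under a finite measure is the unnormalized push-forward. Fix any $\lambda>0$ and $\mu\in\mathbb R$.

**Theorem 1 (the measure).** *There are numbers $\alpha_\varepsilon,\beta_\varepsilon$, depending only on $\lambda,\mu,\varepsilon$, such that for every closed three-manifold $M$ the measures*
$$
\det{}_\zeta(\Delta+1)^{-1/2}\exp\Big(-\int_M(\lambda\phi^4+\alpha_\varepsilon\phi^2+\beta_\varepsilon)\Big)\,\mathcal N\big(0,e^{-\varepsilon^2(\Delta+1)}G\big)(d\phi)
$$
*converge weakly on $\mathcal D'(M)$, as $\varepsilon\to0$, to a measure $\nu_M$ of mass $Z(M)\in(0,\infty)$. For $f\in C^\infty(M)$,*
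$$
\lim_{t\to\infty}t^{-4/3}\log\int e^{t\phi(f)}d\nu_M=\tfrac34(4\lambda)^{-1/3}\int_M|f|^{4/3}.\tag{1.1}
$$
*In particular $\nu_M$ is not Gaussian, and it determines $\lambda$.*

Here $\mu$ is the free finite part of $\alpha_\varepsilon$. The limit is the same for a large class of cutoffs (Proposition 4.3). This class contains mollification on flat tori, so there $\nu_M/Z(M)$ is the usual $\Phi^4_3$ measure.

**Theorem 2 (Markov property).** *Let $Y\subset M$ be any smooth closed two-sided surface; no product structure is assumed. Under $\nu_M$ the field has a trace $\eta\in\mathcal D'(Y)$, determined by the field in any one-sided neighbourhood of $Y$. If $M\setminus Y=M_1\sqcup M_2$ with $M_i$ open, then $\phi|_{M_1}$ and $\phi|_{M_2}$ are conditionally independent given $\eta$. Consequently $\nu_M$ is reflection positive for every isometry that fixes $Y$ pointwise and exchanges $M_1$ and $M_2$.*

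**Theorem 3 (Segal's axioms).** *To each closed surface $Y$ one can assign a probability measure $\sigma_Y$ on $\mathcal D'(Y)$, and to each bordism $\Sigma$ a function $A_\Sigma\in L^2(\sigma_{\partial\Sigma})$ and a probability kernel $\nu^\eta_\Sigma$ from boundary fields to interior fields, with the following properties.*

*(a) The assignments are isometry invariant and take disjoint unions to products. For closed $M$, $A_M=Z(M)$.*

*(b) If $\partial\Sigma_i=Y_i\sqcup Y$ and $\Sigma=\Sigma_1\cup_Y\Sigma_2$, then*
$$
A_\Sigma(\eta_1,\eta_2)=\int A_{\Sigma_1}(\eta_1,\eta)A_{\Sigma_2}(\eta,\eta_2)\,\sigma_Y(d\eta).
$$

*(c) Let a closed $M$ be cut along $Y$ into bordisms $\Sigma_v$, each component of $Y$ bounding two different pieces. Under $\nu_M$ the trace has law $\big(\prod_vA_{\Sigma_v}\big)\sigma_Y$. Given the trace, the fields in the pieces are independent, with laws $\nu_{\Sigma_v}^{\eta|\partial\Sigma_v}$.*

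*(d) $A_{Y\times[0,t]}$ is the kernel of $e^{-tH_Y}$ for a self-adjoint operator $H_Y$ on $L^2(\sigma_Y)$, and $\operatorname{Tr}e^{-tH_Y}=Z(Y\times\mathbb R/t\mathbb Z)$. All bordism operators are trace class, and self-gluing corresponds to partial trace.*

*(e) The lowest eigenvalue of $H_Y$ is simple, and $A_\Sigma>0$ almost everywhere.*

Thus $Y\mapsto L^2(\sigma_Y)$, $\Sigma\mapsto A_\Sigma$ is a functorial QFT in the sense of [Ka, Definition 1.1], and reversing a bordism gives the adjoint operator. We use no stochastic PDE, and we do not prove that $\nu_M/Z(M)$ is the invariant measure of [BDFT].

**Method.** We use the variational method of Barashkov and Gubinelli [BGub], in the unit-time form of [OOT], but only to prove bounds that lose powers of $|\log\varepsilon|$. Such bounds need no paracontrolled calculus. They suffice because the derivative of the free energy along an interpolation between two cutoffs gains a power of $\varepsilon$. For a cutoff adapted to a surface, the same estimate gives approximation in total variation. This carries conditional independence and gluing to the limit, although the limiting measures are singular. As in [Pi], amplitudes are square roots of boundary laws on doubles.

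## 2. Approximations and local counterterms

Fix a closed three-manifold $M$. Put $d=\min(\operatorname{dist},1)$ and $\rho=d+\varepsilon$, with $\varepsilon$ small. Arguments of fields and kernels are often written as subscripts.

A *reference kernel* is a symmetric kernel $\Gamma$ for which $w=\Gamma-1/(4\pi d)$ is Lipschitz on $M\times M$. By the Hadamard parametrix, $G$ is one. An *$\varepsilon$-approximation of $\Gamma$* is a centred Gaussian field with continuous covariance $C$ such that
$$
|C|\le c_0/\rho,\qquad|C-\Gamma|\le c_0\varepsilon/d^2,\qquad C\le c_0G\ \text{ as operators}.\tag{2.1}
$$
We regard the field as a random element of $L^4(M)$. We write $a\lesssim b$ for $a\le cb$, and $a\lessapprox b$ for $a\le c|\log\varepsilon|^cb$. Constants may depend on the geometry and on $\Gamma,c_0,\lambda,\mu$, but not on $\varepsilon$.

Condition (2.1) implies
$$
|C_{xu}-C_{yu}|\lesssim\rho_{xy}\big(\rho_{xu}^{-2}+\rho_{yu}^{-2}\big).\tag{2.2}
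$$
If $\min(\rho_{xu},\rho_{yu})\le2\rho_{xy}$, this follows from the first bound in (2.1). Otherwise $d_{xu},d_{yu}\ge\varepsilon$. Then the second bound lets us replace $C$ by $\Gamma$, for which (2.2) is clear.

Put $r=\varepsilon^{1/3}$, let $\mathbb B_x$ be the ball of radius $r$ about $x$, and set
$$L=C-w=\frac1{4\pi d}-(\Gamma-C).$$
The counterterms are
$$
\begin{aligned}
b_0(x)&=L_{xx},&b_1(x)&=\int_{\mathbb B_x}L_{xy}^3\,dy+\frac{\log(1/r)}{(4\pi)^2},\\
b_2(x)&=\int_{\mathbb B_x}L_{xy}^4\,dy+\frac1{(4\pi)^3r},\quad&b_3(x)&=\iint_{\mathbb B_x^2}L_{xy}^2L_{yz}^2L_{zx}^2\,dy\,dz+c_*\log(1/r).
\end{aligned}\tag{2.3}
$$
Here $c_*\log(1/r)$ is the integral of $(4\pi)^{-6}(|y||z||y-z|)^{-2}$ over $\{r<\max(|y|,|z|)<1\}\subset\mathbb R^6$. It has this form by scaling.

An *action* for the approximation is a functional
$$
S(\phi)=\int_M\Big(\lambda\,{:}\phi^4{:}_{b_0}+(\mu+48\lambda^2b_1)\,{:}\phi^2{:}_{b_0}+12\lambda^2b_2-288\lambda^3b_3\Big),
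$$
in which each $b_i$ may be altered by a measurable function bounded by $c_0\varepsilon^{1/3}$. The subscript means Wick ordering with variance $b_0(x)$. Changing $L$ by $O(\varepsilon)$ changes the $b_i$ by $O(\varepsilon|\log\varepsilon|)$, which is within this tolerance.

Wick products without a subscript refer to $C$. For a bounded function $q$ put $\gamma_x=q_x+48\lambda^2\int C_{xy}^3dy$ and
$$
V_{C,q}(\phi)=\int\big(\lambda\,{:}\phi^4{:}+\gamma\,{:}\phi^2{:}\big)+12\lambda^2\iint C^4-288\lambda^3\iiint C_{xy}^2C_{yz}^2C_{zx}^2 .
$$

**Lemma 2.1.** *Every action has the form $S=V_{C,q}+c_S$ with $\|q-q_\Gamma\|_\infty+|c_S-c_\Gamma|\lessapprox\varepsilon^{1/3}$. The bounded function $q_\Gamma$ and the number $c_\Gamma$ depend only on $M,\Gamma,\lambda,\mu$.*

*Proof.* We claim that there are bounded functions $f_i$, determined by $\Gamma$, such that up to uniform errors $O(\varepsilon^{1/3})$,
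$$
\int C_{xy}^3dy=b_1+f_1,\quad\int C_{xy}^4dy=b_2+4w_{xx}b_1+f_2,\quad\iint C_{xy}^2C_{yz}^2C_{zx}^2\,dy\,dz=b_3+f_3 .
$$
Inside $\mathbb B_x$, or $\mathbb B_x^2$ for the third integral, use
$$C^3=L^3+O(\rho^{-2}),\qquad C^4=L^4+4w_{xx}L^3+O(\rho^{-2}),\qquad C^2=L^2+O(\rho^{-1}).$$
In each case the error integrates to $O(r)$.

Outside this region replace $C$ by $\Gamma$. The errors are $O(\varepsilon/r)$, $O(\varepsilon/r^2)$ and $O((\varepsilon/r)^{1/2})$. For the last one we use $|C^2-\Gamma^2|\lesssim\varepsilon^{1/2}d^{-5/2}$.

Now take normal coordinates at $x$ and let $p=1/(4\pi|\cdot|)$. Consider the shell where $d_{xy}$, or $\max(d_{xy},d_{xz})$ for the third integral, lies in $[s,2s]$. The three integrands, with their volume elements, differ there from $p^3$, $p^4+4w_{xx}p^3$ and $p(y)^2p(y-z)^2p(z)^2$ by $O(s)$ in $L^1$. The Euclidean integrands produce the explicit functions of $r$ in (2.3). The errors are summable over dyadic shells, with tail $O(r)$. This proves the claim.

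Finally let $v=C_{xx}-b_0=w_{xx}+O(\varepsilon^{1/3})$. Then ${:}\phi^4{:}_{b_0}={:}\phi^4{:}+6v\,{:}\phi^2{:}+3v^2$ and ${:}\phi^2{:}_{b_0}={:}\phi^2{:}+v$. Since $|b_1|\lessapprox1$, substitution gives the lemma with
$$q_\Gamma=\mu+6\lambda w_{xx}-48\lambda^2f_1,\qquad c_\Gamma=\int\big(3\lambda w_{xx}^2+\mu w_{xx}-12\lambda^2f_2+288\lambda^3f_3\big).\qquad\square$$

## 3. Stability up to logarithms

Fix $C$ satisfying (2.1), and let $V=V_{C,q}$ with $\|q\|_\infty\lesssim1$. Then $\|\gamma\|_\infty\lessapprox1$. Let $\mathcal H$ be the Cameron–Martin space of $C$, with norm $\|\cdot\|$. By (2.1), $\|K\|_{H^1}\lesssim\|K\|$.

### 3.1 The variational formula

Let $(X_t)_{0\le t\le1}$ be Brownian motion with covariance $tC$, and put $X=X_1$. Let $F:L^4(M)\to\mathbb R$ be Borel, bounded below and of polynomial growth. The Boué–Dupuis formula states that
$$
-\log\mathbb Ee^{-F(X)}=\inf_u\mathbb E\Big[F\Big(X+\int_0^1u_t\,dt\Big)+\frac12\int_0^1\|u_t\|^2dt\Big].\tag{3.1}
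$$
The infimum is over progressively measurable $\mathcal H$-valued $u$ with $\mathbb E\int\|u_t\|^2dt<\infty$. See [BD], and [HW, Theorem 1.1] for unbounded $F$. In infinite dimensions, "$\ge$" follows by conditioning $F$ on finitely many coordinates, and "$\le$" is Girsanov's entropy bound.

Given a deterministic $h\in\mathcal H$, write $u=u^\circ+v$ and set
$$
u_t^\circ=-4\lambda\,C({:}X_t^3{:}),\qquad W=\int_0^1u_t^\circ\,dt,\qquad K=h+\int_0^1v_t\,dt .
$$
Here ${:}X_t^3{:}$ is Wick ordered with respect to $tC$, so it is a martingale. Then
$$
-\log\mathbb Ee^{-V(X+h)}=\inf_vI(v),\qquad I(v):=\mathbb E\Big[V(X+W+K)+\frac12\int_0^1\|u_t\|^2dt\Big].
$$

### 3.2 Graphs

Call a loopless multigraph *sparse* if every set of $n\ge2$ vertices spans at most $3(n-1)$ edges.

**Lemma 3.1.** *For a sparse graph, the integral of $\prod_{\text{edges }xy}\rho_{xy}^{-1}$ over all vertices but one is $\lessapprox1$, uniformly in the remaining vertex. A loopless graph with degrees at most $4$ and no quadruple edge is sparse.*

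*Proof.* By Nash-Williams' theorem [NW], a sparse graph is a union of three edge-disjoint forests. Apply Hölder's inequality with exponents $3,3,3$. Then integrate each forest leaf by leaf, using $\sup_x\int\rho_{xy}^{-3}dy\lessapprox1$. The second assertion holds because $2n\le3(n-1)$ for $n\ge3$. $\square$

Consider a functional $\int k_x\,{:}\phi_x^a{:}$ or $\iint k_{xy}\,{:}\phi_x^a\phi_y^b{:}$, and call its integration variables *roots*. Substituting $\phi=X+W+K$ gives a finite sum of *terms* $T$. In a term, each factor $\phi$ is replaced by $X$, $W$ or $K$, and the factors $X$ remain Wick ordered.

Suppose $T$ has $n$ factors $K$. Let $\widehat T$ be obtained by replacing their product by the corresponding Wick product of an independent copy $X'$ of $X$. Each $K\in\mathcal H$ is $\mathbb E'[gX']$ for a Gaussian variable $g$ with $\|g\|_2=\|K\|$. Hence $T=\mathbb E'[\widehat T\,{:}g^n{:}]/n!$. By Cauchy–Schwarz, simultaneously for all $K\in\mathcal H$,
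$$
|T|\le\Xi_T\|K\|^n,\qquad\text{where }\ \Xi_T=(\mathbb E'\widehat T^2)^{1/2}.\tag{3.2}
$$

By Wick's theorem, $\mathbb E\,\Xi_T^2$ is a finite sum of integrals indexed by graphs. The vertices are two copies of the roots, and one vertex $z$ for each factor $W$ in either copy. Each $z$ is joined to its root by one edge and has three further legs. The legs are paired into edges, never within one Wick product, so there are no loops. Every edge contributes a factor $O(1/\rho)$. We draw a kernel $k_{xy}=O(\rho_{xy}^{-j})$ as $j$ edges between the roots.

### 3.3 The stability bound

**Lemma 3.2.** *For each fixed $\delta\in(0,\lambda)$ there is $\mathcal L\lessapprox1$ such that, for all $h$ and $v$,*
$$I_{-\delta}(v)-\mathcal L\le I(v)\le I_\delta(v)+\mathcal L,$$
*where*
$$I_{\pm\delta}(v)=\mathbb E\Big[(\lambda\pm\delta)\|K\|_{L^4}^4\pm\delta\|K\|^2+\frac12\int_0^1\|v_t\|^2dt\Big].$$

*Proof.* Expand $V(X+W+K)$. The term $\int{:}X^4{:}$ has mean zero. The martingale property gives
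$$
\mathbb E\Big[4\lambda\int{:}X^3{:}(W+K)+\frac12\int\|u_t\|^2dt\Big]=\frac12\mathbb E\int\big(\|v_t\|^2-\|u^\circ_t\|^2\big)dt .
$$
Here $\frac12\mathbb E\int\|u_t^\circ\|^2dt=12\lambda^2\iint C^4$, which cancels the first constant in $V$. The second constant is $\lessapprox1$ in absolute value by Lemma 3.1.

Apart from $\lambda\|K\|_{L^4}^4$, it remains to bound each of the other terms by $\delta'(\|K\|_{L^4}^4+\|K\|^2)+\Xi$, with $\delta'$ arbitrarily small and $\mathbb E\,\Xi\lessapprox1$.

*Degree at most one in $K$.* The graphs have degrees at most $4$, so a quadruple edge would be a connected component. It would join either two roots of degree four with no factor $W$, or the root and the vertex $z$ of ${:}X^3{:}W$. Neither occurs among the remaining terms. So $\mathbb E\,\Xi_T^2\lessapprox1$, and (3.2) and Young's inequality apply.

*Degree two.* These terms are multiples of $\int UK^2$, with $U\in\{{:}X^2{:},\,XW,\,W^2,\,\gamma\}$. We have
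$$
\Big|\int UK^2\Big|=|\langle GU,K^2\rangle_{H^1}|\lesssim\|GU\|_{W^{1,4}}\|K\|_{L^4}\|K\|_{H^1}.
$$
Since $\frac14+\frac12<1$, it suffices that each moment of $\|GU\|_{W^{1,4}}$ is $\lessapprox1$. By hypercontractivity we need only bound the second moments of $GU(x_0)$ and $\nabla GU(x_0)$, uniformly in $x_0$.

The kernels of $G$ and $\nabla G$ are $O(d^{-2})$. In the graph integrals we may replace $d_{x_0x}^{-2}$ by $\rho_{x_0x}^{-2}$. Indeed, the two have comparable integrals over the $\varepsilon$-ball about $x_0$, and on this ball every other factor $\rho^{-1}$ varies by a bounded ratio. Thus $x_0$ is joined to each of the two roots by a double edge. The resulting graphs have degrees at most $4$ and no quadruple edge, so Lemma 3.1 applies.

*Degree three.* Lemma 3.1 gives $\mathbb EW_x^2\lessapprox1$. So each moment of $\|W\|_{L^4}$ is $\lessapprox1$, which handles $\int WK^3$.

Since $C\le c_0G$, the field $X$ is a conditional expectation of a multiple of the free field. Its moments in the Besov space $B^{-3/4}_{\infty,\infty}$ are therefore uniformly bounded. Duality and interpolation give
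$$
\Big|\int XK^3\Big|\lesssim\|X\|_{B^{-3/4}_{\infty,\infty}}\|K^3\|_{L^1}^{1/4}\|K^3\|_{W^{1,1}}^{3/4}\lesssim\|X\|_{B^{-3/4}_{\infty,\infty}}\|K\|_{L^4}^{9/4}\|K\|_{H^1}^{3/4}.
$$
As $\frac9{16}+\frac38<1$, Young's inequality finishes the proof. $\square$

## 4. Comparing two cutoffs

Let $C_0,C_1$ satisfy (2.1) for the same $\Gamma$ and $\varepsilon$. Let $q_0,q_1$ be uniformly bounded, with $\|q_1-q_0\|_\infty\lessapprox\varepsilon^{1/3}$. Let $R\ge1$, and let $h_0,h_1$ have norm at most $R$ in the respective Cameron–Martin spaces, with $\|h_1-h_0\|_\infty\le R\varepsilon^{1/3}$.

Interpolate $C,q,h$ linearly in $s\in[0,1]$, and denote $d/ds$ by a dot. The conditions (2.1) are convex. So is the condition $\langle h,f\rangle^2\le R^2\langle f,Cf\rangle$ for all $f$, which expresses $\|h\|\le R$. Section 3 therefore applies uniformly in $s$. By (2.1),
$$
|\dot C|\lesssim\varepsilon\rho^{-2}\le\rho^{-1}.\tag{4.1}
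$$

Put $z(s)=\mathbb Ee^{-V(X+h)}$, with all data taken at $s$. Gaussian integration by parts gives a form of Polchinski's equation:
$$
z'(s)=\mathbb E\big[(Oe^{-V})(X+h)\big],\tag{4.2}
$$
$$
O=\frac12\iint\dot C_{xy}V'_xV'_y-\int\dot\gamma\,{:}\phi^2{:}-48\lambda^2\iint\dot CC^3+1728\lambda^3\tau-\int\dot hV' .
$$
Here $V'=4\lambda\,{:}\phi^3{:}+2\gamma\phi$ and $\tau=\iiint\dot C_{xy}C_{xy}C_{yz}^2C_{zx}^2$. The term $-\frac12\int\dot C_{xx}V''_x$ has cancelled against the derivative of the Wick ordering. The differentiation is justified because $V$ is a continuous polynomial on $L^4$ and is bounded below.

Wick expansion of $V'_xV'_y$ yields
$$
\begin{aligned}
O={}&\iint\dot C_{xy}\Big[8\lambda^2{:}\phi_x^3\phi_y^3{:}+72\lambda^2C_{xy}{:}\phi_x^2\phi_y^2{:}+8\lambda\gamma_y\big({:}\phi_x^3\phi_y{:}+3C_{xy}{:}\phi_x^2{:}\big)\\
&\qquad\qquad+2\gamma_x\gamma_y\big({:}\phi_x\phi_y{:}+C_{xy}\big)\Big]+1728\lambda^3\tau&&\text{(I)}\\
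&-72\lambda^2\iint\dot C_{xy}C_{xy}^2\,{:}(\phi_x-\phi_y)^2{:}&&\text{(II)}\\
&-\int\big(\dot q\,{:}\phi^2{:}+\dot hV'\big).&&\text{(III)}
\end{aligned}
$$

**Lemma 4.1.** *There is a random variable $\Xi$ with $\mathbb E\,\Xi^2\lessapprox1$ such that, for all $K\in\mathcal H$,*
$$|O(X+W+K)|\le R\varepsilon^{1/3}\,\Xi\,(1+\|K\|)^6.$$

*Proof.* We apply (3.2) to each term.

*Part (III).* The coefficients are $\lessapprox R\varepsilon^{1/3}$. The roots have degree at most $3$, so there is no quadruple edge and the graphs are sparse.

*Part (I).* By (4.1), each kernel is $\lessapprox\rho^{-j}$ and also $\lessapprox\varepsilon\rho^{-j-1}$, with $j\in\{1,2\}$. First draw $j$ edges in both copies. All degrees are then at most $4$. Every component contains a pair of roots joined by exactly $j$ edges, so there is no quadruple edge.

Now use the second kernel bound in the first copy. This gains a factor $\varepsilon$ and adds one edge between its roots $x,y$. The sparsity condition still holds for two vertices. It also holds for $n\ge4$ vertices, since $2n+1\le3(n-1)$.

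It can fail only if three vertices, including $x$ and $y$, already spanned six edges. They then form a component, which is a triangle of double edges. This happens only for the four terms $T$ of ${:}\phi_x^2\phi_y^2{:}$ with one factor $W$ and three factors $X$, and only in graphs where the two copies are disconnected. Replacing these $T$ by $T-\mathbb ET$ removes exactly those graphs. We compute
$$
\mathbb E\big[W_x\,{:}X_xX_y^2{:}\big]=-4\lambda\int_0^16t^3dt\int C_{xz}^2C_{yz}^2\,dz=-6\lambda\int C_{xz}^2C_{yz}^2\,dz .
$$
The four means therefore add up to $-4\cdot72\cdot6\,\lambda^3\tau=-1728\lambda^3\tau$, which cancels the constant in (I). After this cancellation every term has $\mathbb E\,\Xi_T^2\lessapprox\varepsilon$.

*Part (II).* Treat $\phi_x-\phi_y$ as a single factor in the expansion. Choose one such factor in the first copy. In each Wick pairing it contributes a difference $C_{xu}-C_{yu}$, or a combination of two such differences, where $u$ is a vertex other than $x,y$. Estimate this by (2.2), and all other differences by the triangle inequality. Bound $\dot CC^2$ by $\varepsilon\rho^{-4}$ in the first copy and by $\rho^{-3}$ in the second.

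We obtain $\varepsilon$ times graphs of the following form. Each pair of roots is joined by three edges and has two outgoing edges in total. One outgoing edge of the first pair is then doubled.

Before doubling, $n$ vertices span at most $2n$ edges. Indeed, within a vertex set a complete pair of roots has total degree at most $8$, a lone root has degree at most $2$, and a vertex $z$ has degree at most $4$. Three vertices span at most five edges, for the following reasons:

* a lone root makes the degree sum at most $10$;
* a pair of roots and a third vertex span at most $3+2$ edges;
* three vertices $z$ each have an edge leaving the set.

After doubling, no edge has multiplicity above $3$. So the graphs are sparse, and again $\mathbb E\,\Xi_T^2\lessapprox\varepsilon$. $\square$

**Lemma 4.2.** *(i) $|\log z(1)-\log z(0)|\lessapprox R^{25}\varepsilon^{1/3}$.*

*(ii) Let $\phi_0,\phi_1$ be jointly Gaussian with covariances $C_0,C_1$. Let $F$ be a $[0,1]$-valued random variable such that $\phi_1-\phi_0$ is independent of $(F,\phi_0)$. Then $z_i=\mathbb E[Fe^{-V_{C_i,q_i}(\phi_i)}]$ satisfy*
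$$|z_1-z_0|\lesssim\varepsilon^{1/4}z_0+\exp(-\varepsilon^{-1/80}).$$

*Proof.* Put $J=|O/(R\varepsilon^{1/3})|^{1/6}$. At fixed $\varepsilon$ it grows at most linearly on $L^4$, so (3.1) applies to $V-J$. Lemma 4.1 gives $J(X+W+K)\le\Xi^{1/6}(1+\|K\|)$. Use Lemma 3.2 with small $\delta$, together with $\|K\|^2\le2R^2+2\int\|v_t\|^2dt$. This gives
$$
\log\mathbb E\big[e^{J-V}(X+h)\big]\lessapprox R^2.\tag{4.3}
$$
The choice $v=0$ gives $-\log z(s)\lessapprox R^4$.

Let $\langle\cdot\rangle$ denote expectation with weight $e^{-V}/z(s)$. Then $\log\langle e^J\rangle\lessapprox R^4$, and the resulting exponential tail bound gives $\langle J^6\rangle\lessapprox R^{24}$. By (4.2), $|z'/z|\le\langle|O|\rangle\lessapprox R^{25}\varepsilon^{1/3}$. This proves (i).

For (ii), take $h=0$, $R=1$ and $\phi_s=\phi_0+\sqrt s(\phi_1-\phi_0)$. Integration by parts in $\phi_1-\phi_0$ proves (4.2) with $F$ inserted. Where $|O|>\varepsilon^{1/4}$ we have $J>\varepsilon^{-1/72}$. So (4.3) gives
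$$|\dot z_s|\le\varepsilon^{1/4}z_s+\mathbb E\big[|O|1_{|O|>\varepsilon^{1/4}}e^{-V}\big]\le\varepsilon^{1/4}z_s+c\exp(-\varepsilon^{-1/80}).$$
Apply Gronwall's inequality. $\square$

Now let $(\phi_\varepsilon)$ be a family of $\varepsilon$-approximations of $\Gamma$, with a common $c_0$ and with actions $S_\varepsilon$. Let $g$ be a centred variable, jointly Gaussian with the family, and put $h_\varepsilon(x)=\mathbb E[g\phi_\varepsilon(x)]$. We say that $g$ has *profile* $h$ and *size* at most $R$ if $\|g\|_2\le R$ and $\|h_\varepsilon-h\|_\infty\le R\varepsilon^{1/3}$ for all $\varepsilon$.

**Proposition 4.3 (convergence and universality).** *For such $g$,*
$$
\log\mathbb Ee^{g-S_\varepsilon(\phi_\varepsilon)}=\tfrac12\|g\|_2^2+\mathcal F_\Gamma(h)+O\big((1+R)^{25}\varepsilon^{1/4}\big),
$$
*where $\mathcal F_\Gamma(h)\in\mathbb R$ does not depend on the family or the actions. Moreover $\mathbb E[g^2e^{-S_\varepsilon(\phi_\varepsilon)}]\lesssim R^2$.*

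*Proof.* By the Cameron–Martin formula, the expectation equals $e^{\|g\|_2^2/2}\,\mathbb Ee^{-S_\varepsilon(\phi_\varepsilon+h_\varepsilon)}$, and $\|h_\varepsilon\|\le\|g\|_2$. For $\varepsilon'\in[\varepsilon/2,\varepsilon]$, an $\varepsilon'$-approximation is an $\varepsilon$-approximation with constant $2c_0$. Compare the two by Lemmas 2.1 and 4.2(i), and sum over dyadic scales. This gives convergence at the stated rate. Comparing two families at the same $\varepsilon$ shows that their limits agree.

For $R\le1$ the expectations are uniformly bounded, by this comparison and Lemma 3.2 at one fixed $\varepsilon$. The last assertion follows from $g^2\le e^g+e^{-g}$ and scaling. $\square$

In particular, the joint law of finitely many variables of finite size, weighted by $e^{-S_\varepsilon}$, converges weakly, because its Laplace transform converges everywhere.

## 5. Proof of Theorem 1

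Take $C=\int_{\varepsilon^2}^\infty e^{-t(\Delta+1)}dt$. The Gaussian upper bound for the heat kernel gives (2.1) with $\Gamma=G$. Near the diagonal,
$$e^{-t(\Delta+1)}(x,y)=(4\pi t)^{-3/2}e^{-d^2/4t}+O(t^{-1/2}).$$
Hence $L=L^0(d)+O(\varepsilon)$, where $L^0(d)=\int_{\varepsilon^2}^\infty(4\pi t)^{-3/2}e^{-d^2/4t}dt$.

In normal coordinates the metric is Euclidean up to $O(d^2)$. So the functions (2.3) are within $O(r)$ of the constants obtained from $L^0$ on $\mathbb R^3$. We use these constants in the action. This defines $\alpha_\varepsilon$ and $\beta_\varepsilon$ independently of $M$.

Realize the free field as $\phi=\phi_\varepsilon+\chi_\varepsilon$, with $\chi_\varepsilon$ independent of $\phi_\varepsilon$ and of covariance $G-C\le\varepsilon^2$. For Lipschitz $h$ put $\phi[h]=\langle\phi,h\rangle_{H^1}$. This variable has $h_\varepsilon=e^{-\varepsilon^2(\Delta+1)}h$. Its profile is therefore $h$, and its size is at most a constant times
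$$\|h\|_*:=\|h\|_{H^1}+\|h\|_{C^{1/2}}.$$

Proposition 4.3 gives convergence of the finite-dimensional laws of $\phi$. Its second-moment bound gives tightness in $H^{-s}(M)$ for large $s$. The weight does not involve $\chi_\varepsilon$, so the weighted law of $\phi_\varepsilon$ has the same limit. Multiplying by the determinant defines $\nu_M$, and
$$
\int\phi[h]^2d\nu_M\lesssim\|h\|_*^2.\tag{5.1}
$$
Every Lipschitz function is a $\|\cdot\|_*$-limit of smooth functions. So $\phi[h]$ is defined in $L^2(\nu_M)$ for all Lipschitz $h$, and these variables have the limiting joint laws found above. By construction $\nu_M$ is isometry invariant, and $\nu_{M\sqcup M'}=\nu_M\otimes\nu_{M'}$.

To prove (1.1), apply Proposition 4.3 to $g=t\phi(f)$ with $\varepsilon=t^{-100}$. By Lemma 2.1 and (3.1), with $h=0$ in the definition of $I$,
$$
\log\int e^{t\phi(f)}d\nu_M=\sup_v\big(t\,\mathbb E\langle f,K\rangle-I(v)\big)+O(1).
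$$
We used $\mathbb EX=\mathbb EW=0$. The constant $\mathcal L$ in Lemma 3.2 is now bounded by a power of $\log t$.

Pointwise maximization of $tfK-(\lambda-\delta)K^4$ gives the upper bound in (1.1) as $\delta\to0$. For the lower bound take $v=t^{1/3}e^{-\varepsilon^2(\Delta+1)}k$ with $k$ smooth. Then $\|v\|^2=O(t^{2/3})$, so the lower limit is at least $\int(fk-(\lambda+\delta)k^4)$. Let $\delta\to0$ and optimize over $k$. $\square$

## 6. Cutting along a surface

Let $Y\subset M$ be a smooth closed two-sided surface. Let $\Delta_D$ be the Dirichlet Laplacian of $M\setminus Y$. Let $P$ be the Poisson operator, so that $(\Delta+1)Pf=0$ off $Y$ and $Pf|_Y=f$. Let $\Lambda$ be the sum of the Dirichlet-to-Neumann operators from the two sides. It is a positive classical elliptic pseudodifferential operator of order one, and
$$G=(\Delta_D+1)^{-1}+P\Lambda^{-1}P^*.$$

For $f\in C^\infty(Y)$ the function $G(f\delta_Y)=P\Lambda^{-1}f$ is Lipschitz. Define the trace under $\nu_M$ by
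$$\eta(f)=\phi[G(f\delta_Y)].$$
By (5.1) it is a random distribution on $Y$.

Let $f_n\to f\delta_Y$ be smooth averages over parallel surfaces on one side of $Y$. Then $Gf_n\to G(f\delta_Y)$ in $H^1$. The functions $Gf_n$ are averages of single-layer potentials with smooth densities, so they are uniformly Lipschitz. They therefore converge in $\|\cdot\|_*$, and $\phi(f_n)\to\eta(f)$ in $L^2(\nu_M)$. This proves the first assertion of Theorem 2.

### 6.1 A cutoff adapted to the surface

Let $B$ be a strictly positive self-adjoint operator on $Y$ with $B-\Lambda$ smoothing. Put
$$\Gamma_B=(\Delta_D+1)^{-1}+PB^{-1}P^*.$$
The operator $\Theta=\Lambda^{-1}-B^{-1}$ is smoothing, so $G-\Gamma_B=P\Theta P^*$ is Lipschitz. Thus $\Gamma_B$ is a reference kernel.

Choose an orthonormal eigenbasis of $\Delta_D+1$ on each component of $M\setminus Y$, and one of $B$ on $Y$. Denote all these eigenfunctions by $e_j$ and their eigenvalues by $\theta_j$. A pair $\Psi=(\xi,\eta)$, consisting of a Dirichlet field and a boundary field, is described by its coordinates $\Psi_j$. A *cylinder function* is a bounded continuous function of finitely many coordinates.

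Under a probability measure $\mathbb P^B$, take independent Brownian motions $\omega_j$ and set
$$
\Psi_j=\theta_j^{-1/2}\omega_j(1),\qquad\Psi_{\varepsilon,j}=\theta_j^{-1/2}\omega_j(t_j),\qquad\phi_\varepsilon=\xi_\varepsilon+P\eta_\varepsilon .
$$
Here $t_j=t_j(\varepsilon)$ is $e^{-\varepsilon^2\theta_j}$ for Dirichlet modes and $e^{-\varepsilon\theta_j}$ for boundary modes. We can write
$$
\Psi_{\varepsilon,j}=t_j\Psi_j+\big(t_j(1-t_j)/\theta_j\big)^{1/2}N_j,\tag{6.1}
$$
where the $N_j$ are independent standard normal variables, independent of $\Psi$.

Let $\kappa_\varepsilon$ be the Markov kernel defined by (6.1). For any finite measure $m$ on $\Psi$, or on $\eta$ alone, we use (6.1) with independent noise to define $\Psi_\varepsilon$, or $\eta_\varepsilon$. Its law is $m\kappa_\varepsilon$. Then $\Psi_\varepsilon\to\Psi$ coordinatewise in measure. Approximation by cylinder functions gives
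$$
\mathbb E_m[F(\eta)\mid\eta_\varepsilon]\to F(\eta)\quad\text{in }L^1,\qquad\text{for every }F\in L^1(m).\tag{6.2}
$$

Finally put
$$Q(\eta)=\det(B^{-1}\Lambda)^{1/2}\exp\big(-\tfrac12\langle\eta,(\Lambda-B)\eta\rangle\big),$$
with a Fredholm determinant. Under the Gaussian measure $Q\mathbb P^B$, the field $\xi+P\eta$ is the free field on $M$.

**Lemma 6.1.** *The field $\phi_\varepsilon$ is an $\varepsilon$-approximation of $\Gamma_B$ under $\mathbb P^B$, and of $G$ under $Q\mathbb P^B$. One action $S_\varepsilon$ serves for both.*

*Proof.* Under $\mathbb P^B$ the covariance $C$ satisfies
$$
\Gamma_B-C=\int_0^{\varepsilon^2}e^{-t(\Delta_D+1)}dt+\int_0^\varepsilon Pe^{-sB}P^*ds.\tag{6.3}
$$
The covariance itself is the sum of the complementary integrals. The Dirichlet heat kernel is dominated by that of $M$, which gives the required bounds for the first summand.

On $Y\times Y$ put $\pi_s=s(s+d)^{-3}$. Then $\int_Y\pi_s(y,\cdot)\lesssim1$, and the composition of kernels satisfies $\pi_s*\pi_t\lesssim\pi_{s+t}$. For $d\le s+t$ the latter follows from the $L^1$–$L^\infty$ bound. For $d>s+t$, split the integral according to the nearer endpoint.

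Gimperlein and Grubb [GG, Theorem 1] prove that a positive classical elliptic operator of order one on a closed surface satisfies $|e^{-sB}(y,y')|\lesssim\pi_s(y,y')$. The usual Poisson kernel bound is $0\le P(x,y)\lesssim\pi_t(\bar x,y)$, where $\bar x\in Y$ is a nearest point to $x$ and $t=d(x,\bar x)$. Therefore
$$
|Pe^{-sB}P^*(x,x')|\lesssim\pi_{s+t+t'}(\bar x,\bar x')\lesssim(s+d_{xx'})^{-2}.
$$
Integration in $s$ gives both pointwise bounds in (2.1). Also $C\le\Gamma_B\lesssim G$ as operators.

Under $Q\mathbb P^B$ the covariance is $C'=C+Pe^{-\varepsilon B}\Theta e^{-\varepsilon B}P^*$. Since $\Theta$ is smoothing, $C'\lesssim G$ and $G-C'=\Gamma_B-C+O(\varepsilon)$ uniformly. So (2.1) holds again, and the two kernels $L$ differ by $O(\varepsilon)$. $\square$

Under either Gaussian measure, $\Psi_j$ has size at most polynomial in $\theta_j$. Under $Q\mathbb P^B$, the Dirichlet coordinates are $\phi[e_j/\theta_j]$ and the boundary coordinates are $\phi[P\Lambda^{-1}e_j]$. They have the same profiles as in Section 5. We use these formulas to define $\Psi$ under $\nu_M$.

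By Proposition 4.3, the law of $\Psi$ under $e^{-S_\varepsilon}\mathbb P^B$ converges weakly to a measure $\nu^B$. By universality, its law under $e^{-S_\varepsilon}Q\mathbb P^B$ converges to its law under $\det_\zeta(\Delta+1)^{1/2}\nu_M$. In both cases $\eta$ is tight in some $H^{-s}(Y)$, where $Q$ is continuous. Testing against cylinder functions times compactly supported continuous functions of $Q$, we obtain
$$
\nu_M=\det{}_\zeta(\Delta+1)^{-1/2}\,Q\,\nu^B\qquad\text{as laws of }\Psi.\tag{6.4}
$$
For $f\in C_c^\infty(M\setminus Y)$ the coefficients $\langle f,e_j\rangle$ decay rapidly. So (5.1) gives
$$
\phi(f)=\sum_j\langle f,e_j\rangle\xi_j+\eta(P^*f)\qquad\nu_M\text{-a.e.}\tag{6.5}
$$

### 6.2 Approximation in total variation

Let $\nu^B_\varepsilon$ be the law of $\Psi_\varepsilon$ under $e^{-S_\varepsilon(\phi_\varepsilon)}\mathbb P^B$.

**Proposition 6.2.** *Uniformly over Borel sets $E$,*
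$$
|\nu^B\kappa_\varepsilon(E)-\nu_\varepsilon^B(E)|\lesssim\varepsilon^{1/4}\nu^B_\varepsilon(E)+\exp(-\varepsilon^{-1/80}).
$$
*In particular, $\|\nu^B\kappa_\varepsilon-\nu^B_\varepsilon\|_{TV}\to0$.*

*Proof.* Fix $\varepsilon$ and a cylinder function $0\le F\le1$. For $\varepsilon'\le\varepsilon$ put
$$z(\varepsilon')=\mathbb E^B\big[F(\Psi_\varepsilon)e^{-S_{\varepsilon'}(\phi_{\varepsilon'})}\big].$$
The increment $\phi_{\varepsilon'/2}-\phi_{\varepsilon'}$ is independent of $(\Psi_\varepsilon,\Psi_{\varepsilon'})$. Iterating Lemmas 2.1 and 4.2(ii) gives, uniformly in $n$,
$$|z(2^{-n}\varepsilon)-z(\varepsilon)|\lesssim\varepsilon^{1/4}z(\varepsilon)+\exp(-\varepsilon^{-1/80}).$$

By (6.1), $F(\Psi_\varepsilon)$ is a bounded continuous function of finitely many $\Psi_j$ and $N_j$. The function $\mathbb E^B[N_j\phi_{\varepsilon'}]$ is $1-t_j(\varepsilon')$ times a fixed bounded function. So $N_j$ has finite size and profile zero. By Proposition 4.3, in the limit $\varepsilon'\to0$ the $N_j$ are still independent standard normal variables, independent of $\Psi$. Hence $z(\varepsilon')\to\nu^B\kappa_\varepsilon(F)$.

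Since $z(\varepsilon)=\nu^B_\varepsilon(F)$, this proves the inequality for $F$. It extends to indicator functions by $L^1$ approximation. $\square$

**End of the proof of Theorem 2.** Take $B=\Lambda$, so that $\nu^B$ is a constant multiple of $\nu_M$. Let $F_i$ be a cylinder function of the Dirichlet coordinates in $M_i$. The action is a sum of integrals over $M_1$ and $M_2$. So under $\nu^B_\varepsilon$, the variables $F_1(\xi_\varepsilon)$ and $F_2(\xi_\varepsilon)$ are conditionally independent given $\eta_\varepsilon$.

Conditional expectations of bounded functions change in $L^1$ by at most a constant times the total variation distance of the measures. By Proposition 6.2, the conditional covariance of $F_1(\xi_\varepsilon)$ and $F_2(\xi_\varepsilon)$ under $\nu^B\kappa_\varepsilon$ therefore tends to zero in $L^1$.

For $F=F_1,F_2,F_1F_2$, independence of the noise and (6.2) give
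$$\mathbb E[F(\xi_\varepsilon)\mid\eta_\varepsilon]\to\mathbb E[F(\xi)\mid\eta]\quad\text{in }L^1.$$
So the two Dirichlet fields are conditionally independent given $\eta$. By (6.5), this is the Markov property.

If $\vartheta$ is a reflection as in the theorem and $F$ is a bounded function of $\phi|_{M_1}$, isometry invariance gives
$$\int\overline{F\circ\vartheta}\;F\,d\nu_M=\int\big|\mathbb E[F\mid\eta]\big|^2d\nu_M\ge0.\qquad\square$$

## 7. Gluing: proof of Theorem 3(a)–(c)

From now on $M$ is cut along $Y$ into bordisms $\Sigma_v$ as in (c), and
$$B=B_Y=2(\Delta_Y+1)^{1/2}.$$
On a collar with normal coordinate $t$, a cutoff of $e^{-tB/2}f$ solves the boundary value problem up to a smoothing error. So $P-e^{-tB/2}$ is smoothing on the collar. Likewise $\Lambda_\Sigma-B/2$ is smoothing, where $\Lambda_\Sigma$ is the Dirichlet-to-Neumann operator of a piece; compare [Le, Theorem 2.1]. Section 6 therefore applies. The kernel $\kappa_\varepsilon$ acts independently on the components of $Y$.

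### 7.1 Factorization before the limit

*The Gaussian factor.* The Burghelea–Friedlander–Kappeler formula [BFK] states that
$$\det{}_\zeta(\Delta+1)=c(Y)\det{}_\zeta(\Delta_D+1)\det{}_\zeta\Lambda.$$
Here $\log c(Y)$ is the integral over $Y$ of a local density. For product collars it depends only on $Y$; its value is computed in [Le, Corollary 1.3]. Also $\det_\zeta\Lambda=\det_\zeta B\cdot\det(B^{-1}\Lambda)$, because $B^{-1}\Lambda-1$ is smoothing. Hence
$$
\det{}_\zeta(\Delta+1)^{-1/2}Q=\prod_vQ_{\Sigma_v},\tag{7.1}
$$
where
$$
Q_\Sigma(\eta)=\det{}_\zeta(\Delta_{\Sigma,D}+1)^{-1/2}\big(c(\partial\Sigma)\det{}_\zeta B_{\partial\Sigma}\big)^{-1/4}e^{-\frac12\langle\eta,(\Lambda_\Sigma-B/2)\eta\rangle}>0 .
$$

*The action.* For a bordism $\Sigma$, compute the counterterms (2.3) on $\widehat\Sigma$, cut along $\partial\Sigma$, under $\mathbb P^B$. Let $S_{\Sigma,\varepsilon}$ be the part of the resulting action that is integrated over $\Sigma$. We claim that $\sum_vS_{\Sigma_v,\varepsilon}$ is an action on $M$.

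Small neighbourhoods of $\Sigma_v$ in $M$ and in $\widehat{\Sigma_v}$ are isometric. It suffices to show that the two kernels (6.3) differ there by $O(\varepsilon)$. The Dirichlet heat kernels agree on $\Sigma_v$ and vanish across its boundary. On the outer collar they differ by $O(t^\infty)$, by locality of the heat kernel.

The measures $P(x,\cdot)$ agree for $x\in\Sigma_v$. For $x$ in the outer collar, both equal $e^{-tB/2}\delta_{\bar x}$ up to a uniformly bounded density. They have bounded mass, and $e^{-sB}$ is uniformly bounded on $L^\infty$. So the kernels $Pe^{-sB}P^*$ differ by $O(1)$. Integration over $0<s<\varepsilon$ proves the claim.

We use this action from now on. For a cylinder function $F\ge0$ of the Dirichlet coordinates on $\Sigma$, define
$$
a^F_{\Sigma,\varepsilon}(\zeta)=\mathbb E\big[F(\xi_\varepsilon)e^{-S_{\Sigma,\varepsilon}(\xi_\varepsilon+P\zeta)}\big],\qquad\zeta\in C^\infty(\partial\Sigma).
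$$
We omit the superscript when $F=1$. Let $\mathfrak n_\varepsilon=\mathcal N(0,B^{-1}e^{-\varepsilon B})$, on whichever surface is under consideration. Let $m^{\mathbf F}$ be the law of $\eta$ under $\big(\prod_vF_v\big)\nu^B$. Since $F_v(\xi_\varepsilon)\to F_v(\xi)$ in measure, Proposition 6.2 gives
$$
\Big\|m^{\mathbf F}\kappa_\varepsilon-\Big(\prod_va^{F_v}_{\Sigma_v,\varepsilon}\Big)\mathfrak n_\varepsilon\Big\|_{TV}\to0.\tag{7.2}
$$

### 7.2 Boundary measures and amplitudes

For connected $Y$, let $\sigma_{Y,t}$ be the normalized law of the trace on $Y\times\{0\}$ under $\nu_{Y\times\mathbb R/t\mathbb Z}$. Put
$$\sigma_Y=\sum_{n\ge1}2^{-n}\sigma_{Y,1/n}.$$
For disconnected $Y$ take the product over components. Let $m_\Sigma$ be the law of the trace on $\partial\Sigma$ under $\nu_{\widehat\Sigma}$.

**Lemma 7.1.** $m_\Sigma\ll\sigma_{\partial\Sigma}$.

*Proof.* Write $\Sigma=\Sigma'\cup N$, where $N$ is a collar of width $1/(2n)$ and $n$ is large. Cut $\widehat\Sigma$ into $\Sigma'$, $N$ and their mirror images. With $F_v=1$, the marginal on $\partial\Sigma$ of the second measure in (7.2) has density
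$$
\Big(\int a_{\Sigma',\varepsilon}(\zeta')a_{N,\varepsilon}(\zeta',\zeta)\,\mathfrak n_\varepsilon(d\zeta')\Big)^2\le\|a_{\Sigma',\varepsilon}\|^2_{L^2(\mathfrak n_\varepsilon)}\int a_{N,\varepsilon}(\zeta',\zeta)^2\,\mathfrak n_\varepsilon(d\zeta').
$$
The first factor on the right is bounded, by (7.2) for $\widehat{\Sigma'}$. The second is the corresponding marginal density for $\widehat N=\partial\Sigma\times\mathbb R/n^{-1}\mathbb Z$.

This domination of measures passes to weak limits. By (6.4), each $\nu^B$ has the same null sets as the corresponding $\nu_M$. So $m_\Sigma$ is absolutely continuous with respect to the product of the $\sigma_{Y',1/n}$ over the components $Y'$ of $\partial\Sigma$. That product is absolutely continuous with respect to $\sigma_{\partial\Sigma}$. $\square$

Define
$$A_\Sigma=(dm_\Sigma/d\sigma_{\partial\Sigma})^{1/2},$$
and let $\nu_\Sigma^\eta$ be the conditional law, under $\nu_{\widehat\Sigma}$, of the field inside $\Sigma$ given its trace. Then $\|A_\Sigma\|_2^2=Z(\widehat\Sigma)$. Property (a) follows from the invariance and multiplicativity of $\nu_M$.

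### 7.3 The product formula

For each distribution $\eta$, the Gaussian measure $\kappa_\varepsilon(\eta,\cdot)$ is equivalent to $\mathfrak n_\varepsilon$. This follows from Kakutani's criterion, since $\sum_j(t_j^2+\theta_jt_j\eta_j^2)<\infty$. So $p_{Y,\varepsilon}=d(\sigma_Y\kappa_\varepsilon)/d\mathfrak n_\varepsilon$ is positive, and it is a product over components. Put
$$\hat a^F_{\Sigma,\varepsilon}=a^F_{\Sigma,\varepsilon}\big/\sqrt{p_{\partial\Sigma,\varepsilon}}\,.$$

Consider $\widehat\Sigma$ with $F$ inserted on both halves. By Lemma 7.1 its measure $m^{(F,F)}$ equals $(\hat a_\Sigma^F)^2\sigma_{\partial\Sigma}$ for some nonnegative $\hat a^F_\Sigma\in L^2(\sigma_{\partial\Sigma})$. Let $\eta$ have law $\sigma_{\partial\Sigma}$. Then (7.2) says that
$$
\big\|\hat a^F_{\Sigma,\varepsilon}(\eta_\varepsilon)^2-\mathbb E[\hat a^F_\Sigma(\eta)^2\mid\eta_\varepsilon]\big\|_{L^1}\to0 .
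$$
Use (6.2) and the inequality $(x-y)^2\le|x^2-y^2|$ for $x,y\ge0$. We get
$$
\hat a^F_{\Sigma,\varepsilon}(\eta_\varepsilon)\to\hat a^F_\Sigma(\eta)\quad\text{in }L^2.\tag{7.3}
$$

Return to a general $M$, and let $\eta$ have law $\sigma_Y$. The components of $Y$ carry independent fields and noises, and each occurs in exactly two pieces. Repeated use of Cauchy–Schwarz therefore gives
$$
\Big\|\prod_vf_v\Big\|_{L^1}\le\prod_v\|f_v\|_{L^2}\tag{7.4}
$$
whenever $f_v$ depends only on the variables of $\partial\Sigma_v$. By (7.3), the product of the $\hat a^{F_v}_{\Sigma_v,\varepsilon}(\eta_\varepsilon)$ converges in $L^1$.

The second measure in (7.2) equals $\big(\prod_v\hat a^{F_v}_{\Sigma_v,\varepsilon}\big)(\sigma_Y\kappa_\varepsilon)$. Testing (7.2) against cylinder functions thus yields
$$
m^{\mathbf F}=\Big(\prod_v\hat a^{F_v}_{\Sigma_v}\Big)\sigma_Y.\tag{7.5}
$$

Put $A^F_\Sigma=Q_\Sigma\hat a^F_\Sigma$. By (6.4), (7.1) and (7.5), the law of $\eta$ under $\big(\prod_vF_v\big)\nu_M$ is $\big(\prod_vA^{F_v}_{\Sigma_v}\big)\sigma_Y$.

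Apply this to $\widehat\Sigma$ with the insertions $(1,1)$, $(F,F)$ and $(F,1)$. They give, in turn,
$$A^1_\Sigma=A_\Sigma,\qquad A_\Sigma^F\le\|F\|_\infty A_\Sigma,\qquad A^F_\Sigma=A_\Sigma\,\mathbb E_{\nu_{\widehat\Sigma}}[F\mid\eta].$$
Products of cylinder functions determine conditional laws. Together with (6.5), this proves (c).

For (b), cut $\widehat\Sigma$ into $\Sigma_1$, $\Sigma_2$ and their mirror images. Apply (c) and integrate out the fields on the two copies of $Y$. The result is
$$A_\Sigma^2=\Big(\int A_{\Sigma_1}A_{\Sigma_2}\,d\sigma_Y\Big)^2 .$$
All amplitudes are nonnegative, so (b) follows. $\square$

## 8. The Hamiltonian: proof of Theorem 3(d), (e)

### 8.1 The semigroup

Let $U_t$ be the operator with kernel $A_{Y\times[0,t]}$. By (a) and (b), the $U_t$ are self-adjoint Hilbert–Schmidt operators with $U_sU_t=U_{s+t}$. So they are positive and trace class, and
$$\operatorname{Tr}U_t=\|U_{t/2}\|_{HS}^2=Z(Y\times\mathbb R/t\mathbb Z).$$
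By Theorem 1 this is a finite Borel function of $t$.

The $U_t$ have a common eigenbasis. Each eigenvalue is a multiplicative function of $t$, and it is bounded on a set of positive measure because it is at most $\operatorname{Tr}U_t$. It is therefore either identically zero or of the form $e^{-tE}$. Hence $U_t$ converges strongly, as $t\to0$, to the projection $\Pi$ onto the closure of the range of $U_{1/2}$.

We show that $\Pi=1$. By (a) we may assume that $Y$ is connected. Let $\eta^t$ be the trace on $Y\times\{t\}$ in $M=Y\times\mathbb R/\mathbb Z$. Translates of a Lipschitz function are continuous in $\|\cdot\|_*$. So (5.1) shows that $\eta^t(f)\to\eta^0(f)$ in $L^2(\nu_M)$.

For a real cylinder function $F$, viewed as a multiplication operator, (c) gives
$$
\int F(\eta^0)F(\eta^t)\,d\nu_M=\|U_{t/2}FU_{(1-t)/2}\|_{HS}^2 .
$$
Letting $t\to0$ gives $\|FU_{1/2}\|_{HS}=\|\Pi FU_{1/2}\|_{HS}$. Thus every such $F$ preserves the range of $\Pi$. It follows that $\Pi$ commutes with $L^\infty(\sigma_Y)$, so it is multiplication by the indicator of a set.

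By (c), $\sigma_{Y,t}$ has density proportional to $\int U_{t/2}(\eta,\eta')^2\sigma_Y(d\eta')$. The complement of that set is therefore null for every $\sigma_{Y,t}$, and hence for $\sigma_Y$. So $\Pi=1$ and $U_t=e^{-tH_Y}$. As $U_{t/2}$ is injective, the same density formula shows that every $\sigma_{Y,t}$ is equivalent to $\sigma_Y$.

Splitting off a collar writes the operator of any bordism with boundary as a product of two Hilbert–Schmidt operators. So it is trace class.

Finally, suppose $\partial\Sigma$ contains two copies of $Y$. Let $\Sigma'$ be obtained by removing a collar of width $t$ at one of them. The self-glued bordism is the union of $\Sigma'$ and $Y\times[0,t]$ along $Y\sqcup Y$. The cylinder has amplitude $\sum_je^{-tE_j}\psi_j\otimes\psi_j$, where $(\psi_j)$ is an orthonormal eigenbasis of $H_Y$. By (b), the self-glued amplitude is
$$\sum_je^{-tE_j}\langle\psi_j\otimes\psi_j,A_{\Sigma'}\rangle=\sum_j\langle\psi_j\otimes\psi_j,A_\Sigma\rangle,$$
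which is the partial trace. This proves (d).

### 8.2 Uniqueness of the vacuum

We first show that two likely events on different cuts cannot be too unlikely to occur together.

**Lemma 8.1.** *In the setting of Section 7, let $E_1,E_2$ be events that depend on $\eta_\varepsilon$ on disjoint sets of components of $Y$. Suppose that $\nu^B_\varepsilon(E_i)\ge c$ for a fixed $c>0$. Then $-\log\nu^B_\varepsilon(E_1\cap E_2)\lessapprox1$.*

*Proof.* Use Section 3 for the covariance of $\phi_\varepsilon$ under $\mathbb P^B$, with $h=0$. Apply (3.1) to $V+s1_{E_i^c}$. Its left side is bounded above uniformly in $s\ge0$ and $\varepsilon$. By Lemma 3.2 there are $\mathcal L\lessapprox1$, independent of $s$, and drifts $v^i$ such that
$$
\tfrac14\,\mathbb E\int\|v_t^i\|^2dt+s\,\mathbb P(X+W+K^i\notin E_i)\le\mathcal L .
$$
Take $s=8\mathcal L$.

The space $\mathcal H$ is the orthogonal sum of a Dirichlet part and one part for each component of $Y$. Let $\Pi_i$ project onto the parts on which $E_i$ depends. Use the drift $v=\Pi_1v^1+\Pi_2v^2$, switched off when $\int_0^t\|v\|^2$ reaches $32\mathcal L$. This happens with probability at most $1/4$. So $X+W+K\in E_1\cap E_2$ with probability at least $1/2$.

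Since $\|K\|_{L^4}^2\lesssim\|K\|^2\le32\mathcal L$, Lemma 3.2 gives $I(v)\le\mathcal L'$ for some $1\le\mathcal L'\lessapprox1$. Now (3.1) yields, for every $s'\ge0$,
$$
\mathbb E[1_{E_1\cap E_2}e^{-V}]+e^{-s'}\,\mathbb Ee^{-V}\ge e^{-\mathcal L'-s'/2}.
$$
As $\mathbb Ee^{-V}\lesssim1$, it suffices to take $s'$ equal to $2\mathcal L'$ plus a large constant. $\square$

We now prove that $U_1$ is irreducible. Suppose that its kernel vanishes on $\Omega\times\Omega^c$, where $0<\sigma_Y(\Omega)<1$. The same then holds for the symmetric kernel $k=\hat a_{Y\times[0,1]}$. Put $k_\varepsilon=\hat a_{Y\times[0,1],\varepsilon}$, which is symmetric and strictly positive.

Let $\sigma^\zeta$ be the conditional law of $\eta\sim\sigma_Y$ given $\eta_\varepsilon=\zeta$. Let
$$T(\zeta,\zeta'):L^2(\sigma^{\zeta'})\to L^2(\sigma^\zeta)$$
have kernel $k/k_\varepsilon(\zeta,\zeta')$. It splits as $T_+\oplus T_-$, according to $\Omega$ and $\Omega^c$.

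For $n=2,4$, cut $Y\times\mathbb R/n\mathbb Z$ into $n$ unit cylinders. Let $m_n$ and $m_{n,\varepsilon}$ be the boundary marginals of $\nu^B$ and $\nu_\varepsilon^B$. With cyclic indices, (7.5) gives
$$
m_{n,\varepsilon}=\prod_ik_\varepsilon(\zeta_i,\zeta_{i+1})\,(\sigma_Y\kappa_\varepsilon)(d\zeta_i),\qquad\frac{d(m_n\kappa_\varepsilon)}{dm_{n,\varepsilon}}=\operatorname{Tr}\prod_iT(\zeta_i,\zeta_{i+1}).
$$
By Proposition 6.2, this density lies in $[0.99,1.01]$ outside a set of $m_{n,\varepsilon}$-measure $O(\exp(-\varepsilon^{-1/80}))$.

For $n=2$ the density is $\|T\|_{HS}^2$, and its exceptional set $\mathcal E$ has measure $\|1_{\mathcal E}k_\varepsilon\|_2^2$. By (7.4), the event $(\zeta_i,\zeta_{i+1})\in\mathcal E$ has $m_{4,\varepsilon}$-measure at most $\|1_{\mathcal E}k_\varepsilon\|_2\|k_\varepsilon\|_2^3$, and $\|k_\varepsilon\|_2$ is bounded.

Let $x_i$ and $y_i$ be the Hilbert–Schmidt norms of $T_+(\zeta_i,\zeta_{i+1})$ and $T_-(\zeta_i,\zeta_{i+1})$. Outside a set of $m_{4,\varepsilon}$-measure $O(\exp(-\frac12\varepsilon^{-1/80}))$, we have shown that
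$$
x_i^2+y_i^2\le1.01\ \text{ for all }i,\qquad x_1x_2x_3x_4+y_1y_2y_3y_4\ge0.99.\tag{8.1}
$$
Put $E_1=\{y_1\le x_1\}$ and $E_2=\{x_3\le y_3\}$. On $E_1\cap E_2$, the first condition in (8.1) implies
$$
x_1x_2x_3x_4+y_1y_2y_3y_4\le\frac{1.01}{\sqrt2}(x_2x_4+y_2y_4)\le\frac{1.01^2}{\sqrt2}<0.99 .
$$
Therefore
$$m_{4,\varepsilon}(E_1\cap E_2)\lesssim\exp(-\tfrac12\varepsilon^{-1/80}).\tag{8.2}$$

On the other hand, $E_1$ is the event that the conditional expectation of $k^21_{\Omega\times\Omega}$ given $(\zeta_1,\zeta_2)$ is at least that of $k^21_{\Omega^c\times\Omega^c}$. The measure $m_4$ is absolutely continuous with respect to $\sigma_Y^{\otimes4}$ and is carried by $\{k(\eta_1,\eta_2)>0\}$. So (6.2) and Proposition 6.2 give
$$m_{4,\varepsilon}(E_1)\to m_4(\eta_1\in\Omega),\qquad m_{4,\varepsilon}(E_2)\to m_4(\eta_3\notin\Omega).$$
Both limits are positive, since the law of a slice is equivalent to $\sigma_Y$. The event $E_1$ depends on $(\zeta_1,\zeta_2)$ and $E_2$ on $(\zeta_3,\zeta_4)$. Thus Lemma 8.1 contradicts (8.2), and $U_1$ is irreducible.

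An irreducible, positivity-preserving, self-adjoint semigroup with a ground state has a simple ground state and is positivity improving [RS, Theorems XIII.43–44]. This applies to $e^{-tH_Y}$ for every $Y$.

Finally, $A_\Sigma=e^{-tH_{\partial\Sigma}}A_{\Sigma'}$, where $\Sigma'$ is $\Sigma$ with a thin collar removed. The function $A_{\Sigma'}$ is nonnegative, and it is nonzero because $\|A_{\Sigma'}\|_2^2=Z(\widehat{\Sigma'})>0$. Hence $A_\Sigma>0$ almost everywhere. This proves (e) and completes the proof of Theorem 3. $\square$
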